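\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{natbib}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{assumption}{Assumption}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Op}{\mathcal{O}_p}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{\bf Optimal Rates and Efficiency in Independent Component Analysis Without Moments}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how accurately independent sources with arbitrary tails can be unmixed. The classical efficiency theory requires finite variances, and without them neither the optimal rate nor an optimal estimator has been available. Our procedure has two steps. The first recovers the entire latent sample with a total squared error that is bounded in probability. In particular, a source with Pareto tails of index $\alpha<2$ is removed from all other components at the rate $n^{1/\alpha}$. The second step estimates the local likelihood, which in general has no Gaussian approximation. If the source densities have finite Fisher information for location, then the rates cannot be improved, the estimated likelihood yields asymptotically exact confidence regions, and the final estimator attains the local asymptotic minimax risk of a statistician who knows the densities. No moment, symmetry or regular variation condition is needed.
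\end{abstract}

\section{Introduction}\label{sec:intro}

Suppose that the $p$-variate observations $x_1,\ldots,x_n$ follow the independent component model
\begin{equation}\label{eq:model}
x_i=\Omega z_i+\mu,\qquad i=1,\ldots,n,
\end{equation}
where $\Omega$ is invertible and the latent vectors $z_i$ are i.i.d.\ with independent components, called sources. The laws of the sources are unknown. The aim of independent component analysis (ICA) is to estimate $\Gamma=\Omega^{-1}$ up to the order and the scales of its rows, which is possible if at most one source is Gaussian \citep{comon}.

For sources with finite variances, the attainable accuracy is well understood. \citet{amari} derived the efficient score, \citet{cb06} constructed an efficient $\sqrt n$-consistent estimator, and \citet{ip} and \citet{hm} developed rank-based methods. The efficient score contains the sources themselves as factors. Accordingly, \citet{cb06} count finite variances among the minimal conditions for discussing efficiency.

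Impulsive signals and disaster-type economic shocks are, however, often modelled with infinite variance, and much less is known in this case. \citet{cb05} proved consistency without moments, and \citet{dn} used consistent unmixing in structural autoregressions with an infinite variance shock. \citet{agnr} gave a polynomial time algorithm under a moment of order greater than one. \citet{sym} argued that, for symmetric heavy-tailed sources, the error of a quasi-likelihood estimator must decrease faster than $n^{-1/2}$. To our knowledge, three questions have remained open: what the optimal rate is, what replaces the information bound, and whether the bound can be reached when the source laws are unknown.

In this paper we answer all three. Let $s_k^2=\sum_i(z_{ik}-\bar z_k)^2$. The contamination of any estimated component by the $k$th source can be reduced to the order $1/s_k$ and, under finite Fisher information, no further. On this scale a few large observations carry a non-vanishing share of the information, and local asymptotic normality fails. Nevertheless, not knowing the source densities costs nothing asymptotically.

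\subsection{Scope and structure of the paper}

The dimension $p\geq 2$ and the source laws are fixed, and $n\to\infty$. We first construct a rate-optimal estimator, and then treat its output as a proxy for the latent sample when estimating the likelihood. Observations with high leverage enter through an estimated density, and all others through an estimated score.

Several ingredients have precedents. Adaptation through an estimated score goes back to \citet{stone} and \citet{bickel}. We estimate the score by the method of \citet{cox}, a variant of which was used by \citet{cb06}. The final estimator is of the type introduced by \citet{pitman}, whose optimality in non-regular problems is a central theme of \citet{ih}. The closest earlier idea is due to \citet{kp}, who built adaptive Pitman-type estimators for explosive autoregressions. Poisson limits of the kind met in Section~\ref{sec:examples} appear in the work of \citet{dkl} on autoregressions with infinite variance. The additional difficulty in \eqref{eq:model} is that the regressors are themselves latent, contaminate one another, and may have entirely different orders of magnitude.

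Section~\ref{sec:prelim} collects the classical results that we use. Section~\ref{sec:main} contains the estimators and the main theorems, and Section~\ref{sec:examples} treats two examples. The proofs are given in the appendix.

\section{Preliminaries on identifiability and likelihood ratios}\label{sec:prelim}

Identifiability in \eqref{eq:model} rests on the following result, see \citet{klr}.

\begin{theorem}[Darmois--Skitovich]\label{thm:ds}
If two linear forms in finitely many independent random variables are independent, then every variable with a nonzero coefficient in both forms is Gaussian or constant.
\end{theorem}

A density $f$ has \emph{finite Fisher information} if it is absolutely continuous and its score $\varphi=f'/f$ satisfies $I=\int\varphi^2f<\infty$. Such a density is bounded and H\"older continuous of order $1/2$, since $f'\in L^1\cap L^2$. Let $\varepsilon_i$ be i.i.d.\ with density $f$, and put $L(a)=\prod_{i\le n}f(\varepsilon_i+a_i)/f(\varepsilon_i)$ for $a\in\R^n$. Since $\|\sqrt{f(\cdot+t)}-\sqrt f\|_2^2\le It^2/4$, and squared Hellinger distances are subadditive over products,
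\begin{equation}\label{eq:hell}
\E L(a)\le1,\qquad \E|L(a)-L(a')|\le\sqrt I\,\|a-a'\|.
\end{equation}
If no coordinate of $a$ dominates, then $L(a)$ has a Gaussian approximation \citep{hs}.

\begin{theorem}[Local asymptotic normality]\label{thm:lan}
Let $a=a^{(n)}$ be deterministic, with $\max_i|a_i|\to0$ and $\|a\|\to s<\infty$. Then
\[
\log L(a)=\sum_ia_i\varphi(\varepsilon_i)-\tfrac12I\|a\|^2+o_p(1),\qquad \sum_ia_i\varphi(\varepsilon_i)\rightsquigarrow\mathcal N(0,Is^2).
\]
\end{theorem}

In this situation the limit law of $L(a)$ has mean one, so the variables $L(a)$ are uniformly integrable. Finally, intersections of at most $p$ half-spaces form a Vapnik--Chervonenkis class. Their empirical probabilities therefore converge uniformly at the rate $\Op(n^{-1/2})$ under every law \citep{vw}.

\section{Optimal estimation of the latent components}\label{sec:main}

The following assumption is in force throughout.

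\begin{assumption}\label{as:1}
The sources have continuous distribution functions, and at most one of them is Gaussian.
\end{assumption}

We fix locations and scales without using moments. Call the law of $y$ \emph{standard} if
\begin{equation}\label{eq:standard}
\E\exp\{-(y-y')^2\}=\tfrac12,\qquad \E\arctan y=0,
\end{equation}
where $y'$ is an independent copy of $y$. The first equation is strictly monotone in the scale, and the second in the location. Hence every law with $\Pp(y=y')<1/2$ is standardized by exactly one increasing affine map. This map is continuous under weak convergence to a continuous law. Without loss of generality, the sources are standard.

For an $n\times p$ matrix $Y$ we denote the rows by $y_i$ and the columns by $y^k$, and we put $\xi^k=(y^k-\bar y_k\one)/\|y^k-\bar y_k\one\|$. For the latent sample $Z$, the corresponding unit vectors are $\zeta^k=(z^k-\bar z_k\one)/s_k$. We measure the quality of a reconstruction $Y$ by
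\[
R(Y,Z)^2=\min_{\sigma}\sum_{j=1}^p\min_{\alpha,\beta\in\R}\|\alpha y^{\sigma(j)}+\beta\one-z^j\|^2,
\]
where $\sigma$ runs over the permutations. Thus $R^2$ is the squared error \emph{summed} over all observations, after removing the indeterminacies of the model.

Let $\mathcal Y$ be the set of matrices $Y$ with rows $y_i=Wx_i+b$, where $W$ is invertible and each column has a standard empirical law. The data are almost surely in general position, so that every $W$ can be standardized when $n>2p$. For a random vector with distribution function $F$ and marginals $F_j$, write $D=\sup_t|F(t)-\prod_jF_j(t_j)|$. Let $D(Y)$ be this quantity for the empirical law of the rows of $Y$. Further, let $\lambda(Y)$ be the smallest eigenvalue of the Gram matrix of $\xi^1,\ldots,\xi^p$, and let $r_{ij}=\#\{l:|y_{lj}|\ge|y_{ij}|\}$. Our criterion is
\begin{equation}\label{eq:T}
T(Y)=\sqrt n\,D(Y)+\frac1{\lambda(Y)}+\sum_{j\ne k}\Big|\sum_i\xi_{ik}\arctan y_{ij}\Big|+\sum_{j\ne k}\sum_i\xi_{ik}^2\sqrt{n/r_{ij}}.
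\end{equation}
The first term measures dependence in the bulk of the data. The third is sensitive on the scale $1/s_k$, and the fourth prevents a large value of one source from leaking into another component.

The first-step estimator is any $\hat Y\in\mathcal Y$ with $T(\hat Y)\le\inf_{\mathcal Y}T+1$, chosen measurably as a function of $\mathcal Y$. The set $\mathcal Y$ is unchanged by invertible affine maps of the data. Hence the joint law of $(\hat Y,Z)$ does not depend on $(\Omega,\mu)$.

\begin{theorem}\label{thm:rate}
Let Assumption~\ref{as:1} hold. After the sources have been ordered and signed to match $\hat Y$,
\begin{equation}\label{eq:rate}
\hat y^j=d_j\Big(z^j+\sum_{k\ne j}e_{jk}\zeta^k\Big)+b_j\one,\qquad j=1,\ldots,p,
\end{equation}
where $e_{jk}=\Op(1)$, $d_j=1+\Op(n^{-1/2})$ and $b_j=\Op(n^{-1/2})$. Consequently $R(\hat Y,Z)=\Op(1)$, and the unmixing matrix $\hat W$ of $\hat Y$ satisfies
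\[
(\hat W\Omega)_{jk}=\Op(1/s_k),\qquad j\ne k.
\]
\end{theorem}

The rate $s_k$ has the order $\sqrt n$ if the $k$th source has finite variance, and is strictly faster otherwise. It does not depend on the tails of the other sources. It is also necessarily random, since for slowly varying tails no deterministic sequence has the same order as $s_k$. For the second step we need one more condition.

\begin{assumption}\label{as:2}
The $j$th source has a density $f_j$ with score $\varphi_j$ and finite Fisher information $I_j$, for $j=1,\ldots,p$.
\end{assumption}

From now on $\xi^k$ refers to $\hat Y$, and $\hat s_k$ is the norm of the centered column $\hat y^k$. Let $\mathcal M$ be the space of $p\times p$ matrices with zero diagonal, with the Frobenius norm $|\cdot|$ and Lebesgue measure. For $v\in\mathcal M$, let $\hat Y(v)$ have the rows $\hat y_i(v)=\hat y_i+v\xi_i$. The \emph{ideal correction} $v^*$ is the $v$ of smallest norm for which the columns of $\hat Y(v)$ are, in some order, non-constant affine functions of $z^1,\ldots,z^p$. We set $v^*=0$ if there is no such $v$, an event of vanishing probability. The matrix $v^*$ expresses the identifiable part of $\Gamma$ in local coordinates: with matched labels, $v^*_{jk}=\hat s_k(\Gamma\hat W^{-1})_{jk}/(\Gamma\hat W^{-1})_{jj}$.

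We next estimate the likelihood of $v^*$. Draw $U$ uniformly from $[1,2]$, independently of the data, and put
\[
\hat q=\frac1{\log n}+\frac1n\sum_{i,j}\min\Big\{1,\frac{|\hat y_{ij}|}{\log n}\Big\},\qquad \hat\tau=U\hat q^{1/4},\qquad N=\lceil\log(1+1/\hat\tau)\rceil.
\]
The high leverage observations for the $j$th component are $J_j=\{i:\sum_{k\ne j}\xi_{ik}^2>\hat\tau^2\}$. The only role of $U$ is to avoid near-ties at the thresholds. The density estimator is
\[
\hat f_j(t)=\frac1{nh}\sum_i(1-|t-\hat y_{ij}|/h)_+,\qquad h=n^{-1/8}.
\]
For the score, fix $C^2$ functions $B_1,B_2,\ldots$ whose span is uniformly dense in $C_0(\R)$, such that $B_l$ vanishes outside $[-l,l]$ and $|B_l|,|B_l'|,|B_l''|\le1$. Suitably scaled cubic B-splines will do. Let $\hat\varphi_j$ be the function $\varphi=\sum_{l\le N}c_l\{B_l-n^{-1}\sum_iB_l(\hat y_{ij})\}$ whose coefficients minimize
\[
\frac1n\sum_i\{\varphi(\hat y_{ij})^2+2\varphi'(\hat y_{ij})\}+\frac1N\sum_{l\le N}c_l^2,
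\]
and let $\hat I_j=n^{-1}\sum_i\hat\varphi_j(\hat y_{ij})^2$. Define
\begin{align*}
\hat Q(v)&=\sum_j\sum_{i\notin J_j}\Big\{\hat\varphi_j(\hat y_{ij})(v\xi_i)_j-\tfrac12\hat I_j(v\xi_i)_j^2\Big\}-n\sum_{j<k}\frac{v_{jk}v_{kj}}{\hat s_j\hat s_k},\\
\hat L(v)&=1\{|v|\le N\}\,e^{\hat Q(v)}\prod_j\prod_{i\in J_j}\hat f_j(\hat y_{ij}(v)),\qquad \hat\rho=\hat L\Big/\int_{\mathcal M}\hat L.
\end{align*}

We compare $\hat\rho$ with the true likelihood. Write the parameter as $\theta=(\Gamma,m)$, where $z_i=\Gamma x_i-m$. For $u\in\mathcal M$, let $G_{jk}=u_{jk}/s_k$ and $\theta_u=((\mathrm I_p+G)\Gamma,\,m+G\Gamma\bar x)$. The latent vectors implied by $\theta_u$ are $z_i+u\zeta_i$, and the likelihood ratio of $\theta_u$ to $\theta$ is
\[
\Lambda(u)=|\det(\mathrm I_p+G)|^n\prod_{i,j}\frac{f_j(z_{ij}+(u\zeta_i)_j)}{f_j(z_{ij})}.
\]
Below, $\pi$ is any continuous, compactly supported probability density on the parameter space, and $\Pp_\pi$ and $\E_\pi$ refer to drawing $\theta$ from $\pi$. We write $x$ for the data together with $U$.

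\begin{theorem}\label{thm:post}
Let Assumptions~\ref{as:1} and \ref{as:2} hold.
\begin{itemize}
\item[i)] With the sources matched to $\hat Y$, for every $M>0$,
\[
\int_{|u|\le M}|\hat\rho(v^*+u)-\hat\rho(v^*)\Lambda(u)|\,du\to_p0.
\]
Moreover, $\lim_{M\to\infty}\limsup_n\E\int_{|u|>M}\hat\rho(v^*+u)\,du=0$.
\item[ii)] If $a_n(x,v)\in[0,1]$ are measurable and Lipschitz in $v$ with a common constant, then
\[
\E_\pi\, a_n(x,v^*)-\E_\pi\int a_n(x,v)\hat\rho(v)\,dv\to0.
\]
\item[iii)] For all $j\ne k$ and all statistics $t_n$, even ones that use $f_1,\ldots,f_p$,
\[
\lim_{\epsilon\to0}\limsup_n\Pp_\pi(|v^*_{jk}-t_n|\le\epsilon)=0.
\]
\item[iv)] For every $\theta$ and $\alpha\in(0,1)$, the interval between the $\alpha/2$ and $1-\alpha/2$ quantiles of $v_{jk}$ under $\hat\rho$ contains $v^*_{jk}$ with probability tending to $1-\alpha$.
\end{itemize}
\end{theorem}

Part ii) says that $\hat\rho$ acts as the posterior distribution of a statistician who knows the densities. Part iii) shows that none of the rates in Theorem~\ref{thm:rate} can be improved. Indeed, suppose that an estimator $W$ has normalized errors $u_{jk}=s_k(W\Omega)_{jk}/(W\Omega)_{jj}=\Op(1)$. By Lemma~\ref{lem:coord}, its own local coordinates are $v^*+u+o_p(1)$. Hence no entry of $u$ can tend to zero in probability throughout an open set of parameters. Part iv) gives confidence regions for $\Gamma$ without the estimation of any tail index.

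Finally, let $\ell:[0,\infty)\to[0,1]$ be a non-decreasing Lipschitz loss. Let $\hat Y^\ell\in\mathcal Y$ minimize
\[
\int\ell\{R(Y,\hat Y(v))\}\hat\rho(v)\,dv
\]
over $Y\in\mathcal Y$ to within $1/n$, the choice depending only on $\mathcal Y$ and $U$.

\begin{theorem}\label{thm:eff}
Let Assumptions~\ref{as:1} and \ref{as:2} hold. The risk $r_n=\E_\theta\,\ell\{R(\hat Y^\ell,Z)\}$ does not depend on $\theta$. Let $Y_n$ be the output of any sequence of invertible unmixing matrix estimators, possibly using $f_1,\ldots,f_p$. Then, for every non-empty open set $\Theta$ of parameters,
\[
\liminf_{n\to\infty}\Big[\sup_{\theta\in\Theta}\E_\theta\,\ell\{R(Y_n,Z)\}-r_n\Big]\ge0.
\]
\end{theorem}

The competitors need not be equivariant or regular, and $\Theta$ may be arbitrarily small. The theorem is stated in terms of a difference because, for irregular tails, the likelihood ratios need not converge and there is no single limit experiment.

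We close the section with a comment on the assumptions. Assumption~\ref{as:2} restricts the smoothness of the sources but places no upper bound on their tails. For instance, it holds for the convolution of an arbitrary law with a Gaussian one, and for all stable and Student laws. It does exclude densities with jumps, for which the location of the jump carries additional information. Theorem~\ref{thm:rate} still applies to these, but we make no claim of optimality.

\section{Example models}\label{sec:examples}

\subsection{Sources with finite variance or regularly varying tails}

Suppose that each source outside a set $\mathcal H$ has a finite variance $\sigma_k^2$. For $k\in\mathcal H$, suppose that $\Pp(|z_{1k}|>t)$ is regularly varying with index $-\alpha_k\in(-2,0)$, and that $\Pp(z_{1k}>t)/\Pp(|z_{1k}|>t)\to w_k$. Choose $a_{nk}$ such that $n\Pp(|z_{1k}|>a_{nk})\to1$.

Let $P_{k1}<P_{k2}<\cdots$ be the points of a unit rate Poisson process on $(0,\infty)$, and let $\delta_{kl}$ be independent signs, positive with probability $w_k$. The variables $z_{ik}/a_{nk}$, arranged by decreasing modulus, converge in law to $(\delta_{kl}P_{kl}^{-1/\alpha_k})_{l\ge1}$ \citep{lwz}. By Karamata's theorem the convergence holds in $\ell^2$. Thus $s_k$ has the exact order $a_{nk}$, which is $n^{1/\alpha_k}$ up to a slowly varying factor. Put
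\[
\chi_{kl}=\delta_{kl}P_{kl}^{-1/\alpha_k}\Big/\Big(\sum_{r\ge1}P_{kr}^{-2/\alpha_k}\Big)^{1/2}.
\]
Let $\varepsilon_{jkl}$ have the density $f_j$. Let $S=(S_{jk})_{k\notin\mathcal H,\,j\ne k}$ be centered Gaussian with $\mathrm{Var}(S_{jk})=I_j$, with $\mathrm{Cov}(S_{jk},S_{kj})=1/(\sigma_j\sigma_k)$ for $j,k\notin\mathcal H$, and with all other covariances zero. The sequences $\chi_k$, the variables $\varepsilon_{jkl}$ and the vector $S$ are taken to be mutually independent.

\begin{theorem}\label{thm:limit}
In this setting, under Assumptions~\ref{as:1} and \ref{as:2} and with a fixed labelling of the sources, $\Lambda$ converges in law in $L^1(\{|u|\le M\})$, for every $M$, to
\[
\prod_{k\in\mathcal H}\prod_{j\ne k}\prod_{l\ge1}\frac{f_j(\varepsilon_{jkl}+u_{jk}\chi_{kl})}{f_j(\varepsilon_{jkl})}\;
\exp\Bigg\{\sum_{k\notin\mathcal H}\sum_{j\ne k}\Big(u_{jk}S_{jk}-\frac{I_ju_{jk}^2}2\Big)-\sum_{\substack{j<k\\ j,k\notin\mathcal H}}\frac{u_{jk}u_{kj}}{\sigma_j\sigma_k}\Bigg\}.
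\]
\end{theorem}

For $\mathcal H=\emptyset$ this is the classical Gaussian limit. Theorem~\ref{thm:eff} then gives efficiency for the identifiable part of $\Gamma$ without the technical conditions C3--C7 of \citet{cb06}. For $k\in\mathcal H$, each entry $u_{jk}$ separates from all the others and becomes the slope of a regression on Poisson design points. The bound then involves the whole density $f_j$, and not only its Fisher information.

\subsection{Tail indices of the sources}

\citet{virta} studied the Hill estimator $\hat\gamma$, computed from the $k_n$ largest absolute values of an estimated component. For a $\sqrt n$-consistent unmixing, their conditions require every source to have sample maxima of order $o(\sqrt n)$. Theorem~\ref{thm:rate} removes this restriction.

By \eqref{eq:rate}, $\max_i|\hat y_{ij}/d_j-z_{ij}|=\Op(1)$. Order statistics of absolute values change by at most the largest perturbation of an observation \citep[Lemma 4]{virta}. Let $t_n$ be the $(k_n+1)$th largest of the $|z_{ij}|$, and suppose that $t_n\to_p\infty$. The Hill estimator is an average of logarithms of ratios of the $k_n+1$ largest order statistics. Therefore
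\[
\hat\gamma(|\hat y^j|)-\hat\gamma(|z^j|)=\Op(1/t_n).
\]
Consistency thus carries over to the estimated component, however heavy the other sources are. So does the limit law at the rate $\sqrt{k_n}$, whenever $\sqrt{k_n}/t_n\to_p0$.

\section{Conclusion}

We found the optimal unmixing rates for sources with arbitrary tails and finite Fisher information, and showed that the exact local minimax risk is attained without knowledge of the source laws. Heavy tails make unmixing more accurate, provided that the largest observations are used rather than trimmed.

Our results are asymptotic and concern fixed source laws. Moreover, the first step is a global minimization, for which we claim no fast algorithm. The second step uses only \eqref{eq:rate} and affine equivariance, so any cheaper estimator with these two properties can replace the first. Finding one, and allowing serial dependence or a growing dimension, are natural next problems.

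\appendix

\section{Proofs}

Subsection~\ref{sec:aux} contains three lemmas that do not involve the estimators. The first step is analyzed in Subsection~\ref{sec:pfrate}, the estimated likelihood in Subsection~\ref{sec:pflik}, and the remaining theorems are proved in Subsection~\ref{sec:pfmain}. The constants $c,C>0$ may depend on $p$ and the source laws, and may change from line to line.

\subsection{Auxiliary lemmas}\label{sec:aux}

We begin with the properties of the self-normalized sources. Let $\sigma_k^2\in(0,\infty]$ be the variance of the $k$th source, taken to be infinite if the second moment is infinite.

\begin{lemma}\label{lem:basic}
\begin{itemize}
\item[i)] If $a\in\R^n$ is independent of $z^k$, then $\E\{(a^\top\zeta^k)^2\mid a\}\le\|a\|^2/(n-1)$. In particular, the Gram matrix of $\zeta^1,\ldots,\zeta^p$ tends to $\mathrm I_p$ in probability.
\item[ii)] We have $\sqrt n/s_k\to_p1/\sigma_k$ and $\bar z_k/s_k=\Op(n^{-1/2})$. If $\sigma_k=\infty$, then $\bar z_k/s_k=o_p(n^{-1/2})$.
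\item[iii)] Under Assumption~\ref{as:2}, $\sum_i\varphi_k(z_{ik})\zeta_{ik}=-n/s_k+o_p(\sqrt n)$.
\end{itemize}
\end{lemma}

\begin{proof}
The coordinates of $\zeta^k$ are exchangeable, with sum zero and sum of squares one. Thus $\E\zeta_{ik}^2=1/n$ and $\E\zeta_{ik}\zeta_{lk}=-1/\{n(n-1)\}$ for $i\ne l$, which gives i).

If $\sigma_k<\infty$, then ii) and iii) follow from the law of large numbers, since $\int f_k'=0$ and $\int tf_k'(t)\,dt=-1$. Let $\sigma_k=\infty$. Then $\|z^k\|^2/n\to\infty$, and for every $L$,
\[
\sum_i|z_{ik}|\le Ln+\|z^k\|\,\#\{i:|z_{ik}|>L\}^{1/2}.
\]
Hence $\sum_i|z_{ik}|=o_p(\sqrt n\|z^k\|)$. This gives $s_k/\|z^k\|\to_p1$, part ii), and $\sum_i|\zeta_{ik}|=o_p(\sqrt n)$. The sum in iii) is bounded in modulus by
\[
L\sum_i|\zeta_{ik}|+\Big(\sum_i\varphi_k(z_{ik})^21\{|\varphi_k(z_{ik})|>L\}\Big)^{1/2},
\]
and is therefore $o_p(\sqrt n)$, as is $n/s_k$.
\end{proof}

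The next lemma is a quantitative form of identifiability. Compactly supported test functions make moments unnecessary. Write $z=(z_{(1)},\ldots,z_{(p)})^\top$ for a generic latent vector.

\begin{lemma}\label{lem:stab}
For every $p\times p$ matrix $A$ with rows of unit length, there is a signed permutation matrix $P$ such that $|PA-\mathrm I_p|\le C\,D(Az)$.
\end{lemma}

\begin{proof}
Let $y=Az$ and $D=D(Az)$. For $g_l\in C_c^\infty(\R)$, integration by parts gives
\begin{equation}\label{eq:prod}
\Big|\E\prod_lg_l(y_l)-\prod_l\E g_l(y_l)\Big|\le D\prod_l\|g_l'\|_1.
\end{equation}
This inequality is preserved when the coordinates of $y$ are permuted or multiplied by nonzero constants.

Suppose that $A_\nu\to A$ and $D(A_\nu z)\to0$. By \eqref{eq:prod}, the coordinates of $Az$ are independent. By Theorem~\ref{thm:ds}, two of them can share only the Gaussian source. If they did share it, their joint characteristic function would fail to factorize near the origin. The $p$ nonzero rows of $A$ thus have disjoint supports, and $A$ is a signed permutation matrix. By compactness, it remains to prove that $|H|\le CD$ whenever $y=(\mathrm I_p+H)z$ satisfies \eqref{eq:prod} and $H\in\mathcal M$ is small.

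Fix $j\ne k$, and choose $w_l\in C_c^\infty$ with $\E w_l(z_{(l)})=1$. Put
\[
m(g,h)=\E\, g(y_j)h(y_k)\prod_{l\ne j,k}w_l(y_l).
\]
For small $H$ the integrand vanishes unless $z$ lies in a fixed compact set, so $m(g,h)$ is smooth in $H$. By \eqref{eq:prod},
\[
m(g,h)m(w_j,w_k)-m(g,w_k)m(w_j,h)=O(D).
\]
Take $g,h\in C_c^\infty$ with $\E g(z_{(j)})=\E h(z_{(k)})=0$. Then $m(g,w_k)$ and $m(w_j,h)$ are $O(|H|)$, while $m(w_j,w_k)=1+O(|H|)$. Expanding $m(g,h)$ at $H=0$, we obtain
\begin{equation}\label{eq:lin}
H_{jk}\,\E g'(z_{(j)})\,\E z_{(k)}h(z_{(k)})+H_{kj}\,\E z_{(j)}g(z_{(j)})\,\E h'(z_{(k)})=O(D+|H|^2).
\end{equation}

We may assume that $z_{(j)}$ is not Gaussian. The three functionals $\E g(z_{(j)})$, $\E g'(z_{(j)})$ and $\E z_{(j)}g(z_{(j)})$ are then linearly independent on $C_c^\infty$. Indeed, a linear relation means that the law $\nu$ of $z_{(j)}$ solves $\alpha\nu'=(\beta t+\gamma)\nu$ in the sense of distributions. If $\alpha\ne0$ then $\nu$ is Gaussian, and if $\alpha=0$ then a non-trivial relation makes $\nu$ a point mass.

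Hence the two expectations involving $g$ in \eqref{eq:lin} can be prescribed freely. The two involving $h$ can both be made nonzero. This follows from the same argument if $z_{(k)}$ is not Gaussian, and from $\E z_{(k)}h(z_{(k)})=\sigma_k^2\E h'(z_{(k)})$ if it is. Thus $|H|\le C(D+|H|^2)$, which proves the claim.
\end{proof}

The last lemma controls the tails of a regression likelihood, uniformly in the design.

\begin{lemma}\label{lem:tail}
Fix $c>0$ and $d\ge1$, and let $\varepsilon_i$ be i.i.d.\ with a density $f$ such that $\E\arctan\varepsilon_1=0$. For vectors $a_i\in\R^d$ with $\frac12\mathrm I_d\preceq\sum_{i\le n}a_ia_i^\top\preceq2\mathrm I_d$ and a set $J\subset\{1,\ldots,n\}$, put
\[
[u]^2=\sum_{i\notin J}(u^\top a_i)^2,\qquad A(u)=e^{-c[u]^2}\prod_{i\in J}\frac{f(\varepsilon_i+u^\top a_i)}{f(\varepsilon_i)}.
\]
Uniformly in $n$, $(a_i)$ and $J$, the integral $\int A$ is bounded in probability, and $\int_{|u|>M}A\to_p0$ as $M\to\infty$.
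\end{lemma}

\begin{proof}
Choose $\Phi\ge0$ with $\Phi(t)\to\infty$ as $|t|\to\infty$ and $\E\Phi(\varepsilon_1)<\infty$. For $y\in\R^J$ put
\[
\Psi(y)=\Big|\sum_{i\in J}a_i\arctan y_i\Big|+\sum_{i\in J}|a_i|^2\Phi(y_i).
\]
Then $\E\Psi(\varepsilon)\le C$. Suppose that $\Psi(y),\Psi(y')\le t$ and $y_i-y_i'=u^\top a_i$. Choose $L$ such that $\Phi\ge8t$ outside $[-L,L]$. The indices with $|y_i|>L$ or $|y_i'|>L$ contribute at most $1/4$ to $\sum_i|a_i|^2$. Consequently,
\[
2t|u|\ge\sum_{i\in J}(\arctan y_i-\arctan y_i')\,u^\top a_i\ge\frac{|u|^2/4-[u]^2}{1+L^2},
\]
and so
\begin{equation}\label{eq:diam}
|u|\le C_t(1+[u]).
\end{equation}

Let $\mathcal U=\{u:\Psi((\varepsilon_i-u^\top a_i)_{i\in J})\le t\}$. A change of variables gives
\[
\E\,1\{\Psi(\varepsilon)\le t\}\int_{|u|>M}A\le\E\int_{\mathcal U\cap\{|u|>M\}}e^{-c[u]^2}du.
\]
By \eqref{eq:diam}, the set $\mathcal U\cap\{[u]\le r\}$ has diameter at most $C_t(1+2r)$. Summing over the shells $r-1\le[u]\le r$ bounds the last integral by a convergent series with a deterministic sum $K_t$. Taking $M=0$ proves the first claim.

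If $\Psi(\varepsilon)\le t'$, where $t'\ge t$, then \eqref{eq:diam} shows that only the shells with $r\ge M/C_{t'}-1$ contribute. The upper limit of the expectation as $M\to\infty$ is thus at most $K_tC/t'$, uniformly. Let first $t'$ and then $t$ tend to infinity.
\end{proof}

\subsection{Rate of the first step}\label{sec:pfrate}

There are finitely many ways to order and sign the sources, and each of them preserves our assumptions. We may therefore argue separately on the event that a given one matches $\hat Y$. We take this matching to be the identity. All uses of independence below concern functions of $Z$ and $U$ only, and are made without conditioning on this event.

\begin{proof}[Proof of Theorem~\ref{thm:rate}]
We first show that $T(\hat Y)=\Op(1)$, by evaluating $T$ at the matrix obtained by standardizing each column of $Z$. The first term of \eqref{eq:T} is $\Op(1)$ by the Vapnik--Chervonenkis bound, and the next two by Lemma~\ref{lem:basic}~i). The columns are independent and $\E\zeta_{ik}^2=1/n$. Hence each pair $(j,k)$ contributes at most $n^{-1}\sum_{r\le n}\sqrt{n/r}\le2$ to the expectation of the last term.

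In particular, $D(\hat Y)=\Op(n^{-1/2})$. By the Vapnik--Chervonenkis bound, the same holds for the population quantity $D(Az)$ evaluated at $A=\hat W\Omega$. Lemma~\ref{lem:stab} now yields
\[
\hat y^j=d_j\Big(z^j+\sum_{k\ne j}h_{jk}z^k\Big)+\beta_j\one,\qquad d_j>0,\quad h_{jk}=\Op(n^{-1/2}).
\]
The empirical law of the vector in parentheses converges weakly, in probability, to the law of the $j$th source. By the continuity of the standardization, $d_j\to_p1$ and $\beta_j\to_p0$. We have obtained \eqref{eq:rate} with $e_{jk}=h_{jk}s_k$.

To prove that $e_{jk}=\Op(1)$, we may restrict ourselves to one ordering of the norms, say $s_1\le\cdots\le s_p$. We use induction on $j$, assuming the bound for all rows $k<j$. Write $\xi^k=\sum_lm_{kl}\zeta^l$. By Lemma~\ref{lem:basic}~i), with probability tending to one, $|m_{kl}|\le2$ and $\hat s_k\ge d_ks_k/2$. Thus, for $k\ne j$,
\begin{equation}\label{eq:mkj}
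|m_{kj}|\le2|h_{kj}|s_j/s_k=2|e_{kj}|/s_k=\Op(n^{-1/2}).
\end{equation}
Here we used $s_j\le s_k$ when $k>j$, and the induction hypothesis when $k<j$.

Inverting the relation between $\hat Y$ and $Z$, we find $\alpha\to_p1$ such that $\hat y^j-\alpha z^j$ lies in the span of $\one$ and the $\xi^k$, $k\ne j$. Choose $\beta$ such that $\varepsilon=\alpha z^j+\beta\one$ satisfies $\sum_i\arctan\varepsilon_i=0$. Then $\beta\to_p0$. The vector $w=\hat y^j-\varepsilon$ has the two representations
\[
w=\bar w\one+\sum_{k\ne j}\gamma_k\xi^k=\bar w\one+\sum_l\kappa_l\zeta^l.
\]
As $1/\lambda(\hat Y)=\Op(1)$, all $\gamma_k$ and $\kappa_l$ are $\Op(\|w\|)$. By \eqref{eq:mkj}, $\kappa_j=\Op(n^{-1/2}\|w\|)$. Since also $n\bar w^2\le\|w\|^2$, we have, uniformly in $i$,
\begin{equation}\label{eq:wi}
w_i^2\le\Op(\|w\|^2)\Big(\frac1n+\sum_{k\ne j}\xi_{ik}^2\Big),\qquad w_i^2\le\Op(\|w\|^2)\Big(\frac1n+\sum_{l\ne j}\zeta_{il}^2\Big).
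\end{equation}

Consider $\Delta=\sum_i(\arctan\hat y_{ij}-\arctan\varepsilon_i)w_i$. For $l\ne j$, let
\[
F(a,b)=\sum_i\zeta_{il}\arctan(az_{ij}+b),\qquad (a,b)\in[1/2,2]\times[-1,1].
\]
On this rectangle, $\sup|F|\le C\int(|F|+|\partial_aF|+|\partial_bF|+|\partial_a\partial_bF|)$. The corresponding derivatives of $\arctan(at+b)$ are bounded uniformly in $t$. Lemma~\ref{lem:basic}~i) therefore gives $\sup|F|=\Op(1)$, and so $\sum_i\zeta_{il}\arctan\varepsilon_i=\Op(1)$. For $l=j$ this sum is $O(\sqrt n)$, which is compensated by the bound on $\kappa_j$. The sums $\sum_i\xi_{ik}\arctan\hat y_{ij}$ are bounded by $T(\hat Y)$, and the term $\bar w\one$ does not contribute to $\Delta$. Hence
\[
\Delta=\Op(\|w\|).
\]

All terms of $\Delta$ are non-negative, and those with $|\hat y_{ij}|,|\varepsilon_i|\le L$ are at least $w_i^2/(1+L^2)$. Let $p_L$ be the fraction of indices with $|\hat y_{ij}|>L$. For these indices $r_{ij}\le np_L$, so that
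\[
\sum_{i:|\hat y_{ij}|>L}\Big(\frac1n+\sum_{k\ne j}\xi_{ik}^2\Big)\le p_L+T(\hat Y)\sqrt{p_L}.
\]
Here $p_L\to_p\Pp(|z_{1j}|>L)$. Furthermore, with probability tending to one, $|\varepsilon_i|>L$ implies $|z_{ij}|>L/2$, and by independence
\[
\E\sum_{i:|z_{ij}|>L/2}\Big(\frac1n+\sum_{l\ne j}\zeta_{il}^2\Big)=p\,\Pp(|z_{1j}|>L/2).
\]
In view of \eqref{eq:wi}, for any $\eta>0$ we can choose $L$ such that the excluded indices carry at most half of $\|w\|^2$, with probability at least $1-\eta$ for large $n$. On this event $\Delta\ge\|w\|^2/(2+2L^2)$. It follows that $\|w\|=\Op(1)$. Since $d_je_{jk}=\kappa_k$ for $k\ne j$, the induction is complete.

Finally, the mean absolute difference between $z^j+\sum_ke_{jk}\zeta^k$ and $z^j$ is now $\Op(n^{-1/2})$. The empirical law of the former thus satisfies \eqref{eq:standard} up to $\Op(n^{-1/2})$. With probability tending to one, the derivative of the first equation in the scale, and that of the second in the location, are bounded away from zero near the identity map. Also, $\sup_t|\arctan(dt)-\arctan t|=O(|d-1|)$. This gives first $d_j-1=\Op(n^{-1/2})$ and then $b_j=\Op(n^{-1/2})$. The remaining claims follow directly from \eqref{eq:rate}.
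\end{proof}

\subsection{The estimated likelihood}\label{sec:pflik}

From here on, Assumption~\ref{as:2} holds as well, and $e=(e_{jk})\in\mathcal M$. By \eqref{eq:rate},
\begin{equation}\label{eq:xi}
\xi^k=\frac{s_k\zeta^k+\sum_{l\ne k}e_{kl}\zeta^l}{s_k+\Op(1)},\qquad \frac{\hat s_k}{s_k}=1+\Op(n^{-1/2}).
\end{equation}
Thus the two bases $(\xi^k)$ and $(\zeta^k)$ are related by a matrix $\mathrm I_p+\Op(n^{-1/2})$. We write $v^*(\theta')$ for the ideal correction computed, with the same data, as if $\theta'$ were the true parameter.

\begin{lemma}\label{lem:coord}
Uniformly in $|u|\le M$, we have $v^*(\theta_u)=u-e+\Op(n^{-1/2})$. With probability tending to one, the matching of columns and signs is the same for all these $u$. Moreover, $\hat y^j(v^*)=\alpha_jz^j+\beta_j\one$ with $\alpha_j\to_p1$.
\end{lemma}

\begin{proof}
The $j$th source implied by $\theta_u$ is $(\hat y^j-b_j\one)/d_j+\sum_{k\ne j}(u-e)_{jk}\zeta^k$. Express the $\zeta^k$ in the basis $(\xi^k)$. The coefficient of $\xi^j$ is $\Op(n^{-1/2})$, and this term can be absorbed into the multiples of $\hat y^j$ and $\one$. Dividing by the resulting coefficient of $\hat y^j$, which is $1+\Op(n^{-1/2})$, gives a correction of the stated form. By linear independence, it is the only one for this matching. For bounded $v$, the centered and normalized column $\hat y^j(v)$ is within $o_p(1)$ of $\zeta^j$. No other matching is therefore possible with bounded $v$.
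\end{proof}

Next we remove the dependence of the tuning parameters on $\hat Y$. Put
\[
q=\frac1{\log n}+\sum_j\E\min\{1,|z_{1j}|/\log n\},\qquad\tau=Uq^{1/4}.
\]
Then $1/\log n\le q\to0$, and \eqref{eq:rate} gives $\hat q-q=\Op(n^{-1/2})$. The numbers $(\sum_{k\ne j}\xi_{ik}^2)^{1/2}$ are uniformly within $\Op(n^{-1/2})$ of $(\sum_{k\ne j}\zeta_{ik}^2)^{1/2}$. At most $4p\sqrt{\log n}$ of the latter exceed $q^{1/4}/2$. The threshold $\tau$ is independent of them, and is uniform on an interval of length at least $(\log n)^{-1/4}$. With probability tending to one it is thus at a distance greater than $n^{-1/3}$ from all of them, and from the discontinuities of $t\mapsto\lceil\log(1+1/t)\rceil$. We may therefore assume that
\[
J_j=\Big\{i:\sum_{k\ne j}\zeta_{ik}^2>\tau^2\Big\},\qquad N=\lceil\log(1+1/\tau)\rceil.
\]
Both are now measurable with respect to $\mathcal G_j=\sigma(U,z^k:k\ne j)$, which is independent of $z^j$. Note that $N\to\infty$, that $N^C\tau\to0$ for every $C$, and that
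\[
|J_j|\le p/\tau^2\le p/\sqrt q\le p\sqrt{\log n}.
\]

For $u\in\mathcal M$, put $\|u\|_*^2=\sum_j\sum_{i\notin J_j}(u\zeta_i)_j^2$ and
\begin{align*}
Q_j(u)&=\sum_{i\notin J_j}\Big\{\varphi_j(z_{ij})(u\zeta_i)_j-\tfrac12I_j(u\zeta_i)_j^2\Big\},& Q(u)&=\sum_jQ_j(u)-n\sum_{j<k}\frac{u_{jk}u_{kj}}{s_js_k},\\
V_j(u)&=\prod_{i\in J_j}\frac{f_j(z_{ij}+(u\zeta_i)_j)}{f_j(z_{ij})},& V(u)&=\prod_jV_j(u).
\end{align*}
The functions $Q_j$ and $V_j$ depend only on the $j$th row $u_j$ of $u$. We treat the quadratic part first.

\begin{lemma}\label{lem:quad}
\begin{itemize}
\item[i)] With probability tending to one, $\|u\|_*^2\ge cn\sum_{j,k}u_{jk}^2/s_k^2$ for all $u$. Moreover, $\sup_u\{Q(u)+c\|u\|_*^2\}=\Op(1)$.
\item[ii)] Uniformly in $|v|\le N$, we have $\hat Q(v)=Q(e+v)-Q(e)+o_p(1)(1+\|v\|_*^2)$.
\end{itemize}
\end{lemma}

\begin{proof}
i) By the Cauchy--Schwarz inequality, $I_j\sigma_j^2\ge1$, with equality only for a Gaussian source. We can thus choose $0<t_k<\sigma_k^2$ such that $\varrho=\max_{j\ne k}(I_jI_kt_jt_k)^{-1/2}<1$. We claim that, with probability tending to one and for all $u$,
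\begin{equation}\label{eq:lower}
\sum_{i\notin J_j}(u\zeta_i)_j^2\ge n\sum_kt_ku_{jk}^2/s_k^2.
\end{equation}
To see this, keep only the indices with $\max_k|z_{ik}|\le L$, and replace $\bar z$ by the mean of the retained vectors. Both operations decrease the left side. Since $|J_j|=o(n)$, the scatter matrix of the retained vectors, divided by $n$, converges to a diagonal matrix. Its entries tend to $\sigma_k^2$ as $L\to\infty$, and \eqref{eq:lower} follows.

By \eqref{eq:lower} and the inequality of arithmetic and geometric means,
\[
n\sum_{j<k}\frac{|u_{jk}u_{kj}|}{s_js_k}\le\frac\varrho2\sum_jI_j\sum_{i\notin J_j}(u\zeta_i)_j^2.
\]
The vectors $((u\zeta_i)_j)_{i\notin J_j}$ form a $\mathcal G_j$-measurable space of dimension less than $p$. By projecting onto this space we see that, for any $g$ with $\E g(z_{1j})=0$,
\begin{equation}\label{eq:proj}
\Big|\sum_{i\notin J_j}g(z_{ij})(u\zeta_i)_j\Big|\le\Op\big(\{\E g(z_{1j})^2\}^{1/2}\big)\,\|u\|_*
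\end{equation}
uniformly in $u$. Taking $g=\varphi_j$ completes the proof of i).

ii) Fix $j$. Call a term \emph{negligible} if it is $\Op(N^C\tau)$, uniformly in $l\le N$ and $|v|\le N$. Since $\tau\ge(\log n)^{-1/4}$, terms of order $N^Cn^{-1/2}/\tau$ are negligible. By \eqref{eq:rate},
\[
\hat y_{ij}-z_{ij}=d_j(e\zeta_i)_j+(d_j-1)z_{ij}+b_j.
\]
If $\hat y_{ij}$ or $z_{ij}$ lies in $[-N,N]$, then $|z_{ij}|=\Op(N)$ uniformly in $i$. Otherwise every $B_l$, $l\le N$, vanishes together with its derivatives at both points. It follows that the empirical means of $B_l$, $B_l'$ and $B_lB_r$ over $\hat y^j$ are within $\Op(N^Cn^{-1/2})$ of their expectations under $f_j$.

Let $\varphi^\circ=\sum_{l\le N}c^\circ_l\{B_l-\E B_l(z_{1j})\}$ minimize the population version of the criterion defining $\hat\varphi_j$. After integration by parts, this version is $\int(\varphi-\varphi_j)^2f_j+\sum_lc_l^2/N$ up to a constant. By the density of the span, $\varphi^\circ\to\varphi_j$ in $L^2(f_j)$. Consequently,
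\[
\E(\varphi^\circ)'(z_{1j})=-\int\varphi^\circ\varphi_jf_j\to-I_j.
\]
Also $\sum_l(c_l^\circ)^2\le NI_j$. The matrices in the two sets of normal equations are bounded below by $\mathrm I_N/N$. Thus the coefficients of $\hat\varphi_j$ are within $\Op(N^Cn^{-1/2})$ of the $c_l^\circ$. Hence
\begin{equation}\label{eq:score}
\frac1n\sum_i\{\hat\varphi_j(\hat y_{ij})-\varphi_j(z_{ij})\}^2\to_p0,\qquad\hat I_j\to_pI_j.
\end{equation}

By Taylor's theorem, uniformly in $i$ and $l\le N$,
\[
B_l(\hat y_{ij})=B_l(z_{ij})+B_l'(z_{ij})\{d_j(e\zeta_i)_j+(d_j-1)z_{ij}+b_j\}+\Op\Big(\sum_{r\ne j}\zeta_{ir}^2+\frac{N^2}n\Big).
\]
Multiply this by $\zeta_{ik}$, where $k\ne j$, and sum over $i\notin J_j$. For these indices $|\zeta_{ik}|\le\tau$, so the remainders have a negligible sum. For $r\ne j$, the sum $\sum_{i\notin J_j}\{B_l'(z_{ij})-\E B_l'(z_{1j})\}\zeta_{ir}\zeta_{ik}$ has conditional variance at most $\tau^2$ given $\mathcal G_j$, and is negligible as well. Furthermore,
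\[
\Big|\sum_{i\notin J_j}\zeta_{ik}\Big|=\Big|\sum_{i\in J_j}\zeta_{ik}\Big|\le\sqrt p/\tau.
\]
Hence $\sum_{i\notin J_j}g(z_{ij})\zeta_{ik}$ has $L^2$ norm at most $C\sup|g|/\tau$ for every bounded $g$. The terms with $d_j-1$ and $b_j$ are therefore negligible, and so is the effect of centering $B_l$ empirically. Taking the linear combination over $l$, we obtain
\begin{equation}\label{eq:linear}
\sum_{i\notin J_j}\hat\varphi_j(\hat y_{ij})\zeta_{ik}=\sum_{i\notin J_j}\big\{\varphi^\circ(z_{ij})+\E(\varphi^\circ)'(z_{1j})\,(e\zeta_i)_j\big\}\zeta_{ik}+\Op(N^C\tau),\quad k\ne j.
\end{equation}
In particular, these sums are $\Op(1)$. For $k=j$ we use instead \eqref{eq:score}, the bound $|J_j|=o(n)$ and Lemma~\ref{lem:basic}~iii), which give
\begin{equation}\label{eq:own}
\sum_{i\notin J_j}\hat\varphi_j(\hat y_{ij})\zeta_{ij}=-n/s_j+o_p(\sqrt n).
\end{equation}

By \eqref{eq:xi}, $(v\xi_i)_j=(v\zeta_i)_j+\sum_r\eta_r\zeta_{ir}$, where all $\eta_r$ are $\Op(Nn^{-1/2})$ and
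\[
\eta_j=\sum_kv_{jk}e_{kj}/s_k+\Op(N/n).
\]
Combine this with \eqref{eq:linear}, with \eqref{eq:own}, and with \eqref{eq:proj} for $g=\varphi^\circ-\varphi_j$. By part i), $\sqrt n\,|v_{jk}|/s_k\le C\|v\|_*$, and we arrive at
\begin{align*}
\sum_{i\notin J_j}\hat\varphi_j(\hat y_{ij})(v\xi_i)_j={}&\sum_{i\notin J_j}\{\varphi_j(z_{ij})-I_j(e\zeta_i)_j\}(v\zeta_i)_j\\
&-n\sum_k\frac{v_{jk}e_{kj}}{s_js_k}+o_p(1)(1+\|v\|_*).
\end{align*}
Summed over $j$, the main terms form the part of $Q(e+v)-Q(e)$ that is linear in $v$. By \eqref{eq:xi} and \eqref{eq:score}, the quadratic parts of $\hat Q$ and $Q$ differ by $o_p(1)(1+\|v\|_*^2)$.
\end{proof}

The high leverage observations are so few that a crude density estimator suffices for them.

\begin{lemma}\label{lem:lik}
There are random variables $K_n>0$ such that, uniformly over $|v|\le N$ and $|u-e-v|\le n^{-1/3}$,
\begin{equation}\label{eq:star}
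K_n\hat L(v)=\exp\{Q(u)+o_p(1)(1+\|u\|_*^2)\}\,\{V(u)+\Op(n^{-1/17})\}.
\end{equation}
\end{lemma}

\begin{proof}
We have $\Pp(|z_{1j}|>\log n)\le q$ and
\[
\Pp\{|z_{1j}|\le\log n,\ f_j(z_{1j})<(\log n)^{-2}\}\le2/\log n.
\]
Condition on $\mathcal G_j$ and use the bounds on $|J_j|$. With probability tending to one, all $i\in J_j$ satisfy $|z_{ij}|\le\log n$ and $f_j(z_{ij})\ge(\log n)^{-2}$. For these indices, \eqref{eq:rate} and \eqref{eq:xi} give $\hat y_{ij}(v)=z_{ij}+(u\zeta_i)_j+\Op(n^{-1/3})$ uniformly.

The kernel estimator based on $z^j$ has uniform error $O(h^{1/2})+\Op(n^{-1/2}h^{-1})$. This follows from the H\"older continuity of $f_j$ and the uniform convergence of the empirical distribution function. On $[-2\log n,2\log n]$, replacing $z^j$ by $\hat y^j$ changes the estimator by $\Op(h^{-2}n^{-1/2}\log n)$. Therefore, uniformly over $i\in J_j$,
\[
\hat f_j(\hat y_{ij}(v))=f_j(z_{ij}+(u\zeta_i)_j)+\Op(n^{-1/16}).
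\]
The product in $\hat L$ has $r\le p^2\sqrt{\log n}$ bounded factors. After division by $\prod_j\prod_{i\in J_j}f_j(z_{ij})$, it differs from $V(u)$ by at most
\[
r(C\log^2n)^r\,\Op(n^{-1/16})=\Op(n^{-1/17}).
\]
Since $Q(e+v)-Q(u)=\Op(Nn^{-1/3})$, Lemma~\ref{lem:quad} gives the claim with $K_n=e^{Q(e)}/\prod_j\prod_{i\in J_j}f_j(z_{ij})$.
\end{proof}

\subsection{Efficiency and the limit experiment}\label{sec:pfmain}

\begin{proof}[Proof of Theorem~\ref{thm:post}]
i) By Lemma~\ref{lem:coord}, we may apply \eqref{eq:star} with $v=v^*+u$. We may also apply it with $u=0$ and any $v$ close to $v^*$, which yields
\begin{equation}\label{eq:centre}
\sup_{|v-v^*|\le n^{-2/5}}|K_n\hat L(v)-1|\to_p0.
\end{equation}
By Lemma~\ref{lem:quad}~i),
\[
K_n\hat L(v^*+u)\le\Op(1)\,e^{-c\|u\|_*^2}V(u)+\Op(n^{-1/17})\,1\{|v^*+u|\le N\}.
\]
The integral of the last term is $o_p(1)$. The function $e^{-c\|u\|_*^2}V(u)$ is a product over the rows of $u$. Lemma~\ref{lem:tail} applies to the $j$th factor conditionally on $\mathcal G_j$, by Lemma~\ref{lem:basic}~i). Hence $\int K_n\hat L=\Op(1)$, and the contribution of $|u|>M$ tends to zero in probability as first $n$ and then $M$ tend to infinity.

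The integral is also bounded away from zero in probability. Indeed, $Q=\Op(1)$ on bounded sets, and $\E|V_j(u)-1|\le C|u_j|$ by \eqref{eq:hell}. Thus the average of $V_j$ over $|u_j|\le\eta$ exceeds $1/2$ with probability at least $1-C\eta$. This proves the second claim in i), and shows that $\hat\rho(v^*)=\Op(1)$.

For the first claim, by \eqref{eq:star} and \eqref{eq:centre} it suffices to show that
\begin{equation}\label{eq:oracle}
\int_{|u|\le M}|\Lambda(u)-e^{Q(u)}V(u)|\,du\to_p0.
\end{equation}
Define $\tilde V_j$ like $V_j$, with the product taken over $i\notin J_j$. As $G=\Op(n^{-1/2})$ has zero diagonal,
\[
\Lambda(u)=\exp\Big\{-n\sum_{j<k}\frac{u_{jk}u_{kj}}{s_js_k}+o_p(1)\Big\}\prod_jV_j(u)\tilde V_j(u)
\]
uniformly in $|u|\le M$. Let $\mathcal B_t$ be the event that $|\sum_{i\notin J_j}\varphi_j(z_{ij})\zeta_{ik}|\le t$ for all $k\ne j$. It has probability at least $1-C/t^2$, and on it $Q_j$ is bounded for $|u_j|\le M$.

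Given $\mathcal G_j$, the shifts in $\tilde V_j$ are deterministic, bounded by $2Mq^{1/4}$, and have a bounded sum of squares. Theorem~\ref{thm:lan} and uniform integrability give
\[
\E\{|\tilde V_j(u)-e^{Q_j(u)}|\,1_{\mathcal B_t}\mid\mathcal G_j\}\to0.
\]
By a subsequence argument, the convergence is uniform over all such shifts. The factor $V_j(u)$ is conditionally independent of the variable in this expectation, and its conditional mean is at most one. Therefore $\int_{|u_j|\le M}V_j|\tilde V_j-e^{Q_j}|\,du_j\to_p0$. Since $\int_{|u_j|\le M}V_je^{Q_j}du_j=\Op(1)$, multiplication over $j$ gives \eqref{eq:oracle}.

ii) We first establish an approximate invariance. Fix $x$ and $|u|\le M$, and consider the map $\theta\mapsto\theta_u$. Let $\gamma_k$ be the $k$th row of $\Gamma$ multiplied by the square root of $\sum_i(x_i-\bar x)(x_i-\bar x)^\top$. Then $s_k=|\gamma_k|$, and in these linear coordinates the map acts on $\Gamma$ by
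\[
\gamma_j\mapsto\gamma_j+\sum_ku_{jk}\gamma_k/|\gamma_k|.
\]
On the set $\{\min_ks_k\ge n^{1/3}\}$, this is the identity plus a map with Lipschitz constant $O(n^{-1/3})$. The component $m$ is translated by a function of $\Gamma$. On this set the map $\theta\mapsto\theta_u$ is thus injective, with Jacobian $1+O(n^{-1/3})$ uniformly in $x$ and $u$.

Fix $\epsilon\in(0,1)$. Let $\mathcal E$ be the event on which $\min_ks_k\ge n^{1/3}$, the first integral in i) is at most $\epsilon$, and for all $|u|\le M$,
\[
\pi(\theta_u)\ge(1-\epsilon)\pi(\theta),\quad|v^*(\theta_u)-v^*-u|\le\epsilon,\quad\hat\rho(v^*)\le(1+\epsilon)\hat\rho(v^*(\theta_u)-u).
\]
By Lemma~\ref{lem:basic}~ii), $\theta_u-\theta=(G\Gamma,G(\bar z+m))=\Op(n^{-1/2})$. Together with Lemma~\ref{lem:coord} and \eqref{eq:centre}, this shows that $\Pp_\pi(\mathcal E)\to1$. The joint density of parameter and data at $(\theta_u,x)$ equals that at $(\theta,x)$ multiplied by $\Lambda(u)\pi(\theta_u)/\pi(\theta)$, wherever the latter density is positive. A change of variables therefore gives, for every $H\ge0$,
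\begin{equation}\label{eq:change}
\E_\pi\,1_{\mathcal E}\,\Lambda(u)H(\theta_u,x)\le\frac{1+O(n^{-1/3})}{1-\epsilon}\,\E_\pi H(\theta,x).
\end{equation}

Let $K$ be the Lipschitz constant of the $a_n$, and put
\[
H_u(\theta,x)=\{a_n(x,v^*(\theta))+K\epsilon\}\,\hat\rho(v^*(\theta)-u).
\]
On $\mathcal E$ we have
\[
\int_{|u|\le M}a_n(x,v^*+u)\hat\rho(v^*+u)\,du\le\epsilon+(1+\epsilon)\int_{|u|\le M}\Lambda(u)H_u(\theta_u,x)\,du.
\]
Moreover, $\int H_u(\theta,x)\,du=a_n(x,v^*)+K\epsilon$, as $\hat\rho$ is a probability density. (If the matching is not the identity, every $u$ added to or subtracted from a correction is replaced by $Ou$. Here $O$ is the isometry of $\mathcal M$ induced by the matching. By Lemma~\ref{lem:coord} we may require in $\mathcal E$ that $O$ is the same for $\theta$ and $\theta_u$, and the integrals are then unaffected.) By \eqref{eq:change},
\begin{align*}
\E_\pi\int a_n\hat\rho\le{}&\frac{1+\epsilon}{1-\epsilon}\{\E_\pi a_n(x,v^*)+K\epsilon\}+\epsilon\\
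&+\E\int_{|u|>M}\hat\rho(v^*+u)\,du+o(1).
\end{align*}
Let $n\to\infty$, then $\epsilon\to0$ and $M\to\infty$. This gives $\limsup_n\{\E_\pi\int a_n\hat\rho-\E_\pi a_n(x,v^*)\}\le0$. Applying the same to $1-a_n$ proves ii).

iii) Let $w_\epsilon(x)$ be the $\hat\rho$-probability of $\{|v_{jk}-t_n|\le2\epsilon\}$. Apply ii) to
\[
a_n(x,v)=1\{w_\epsilon\le\eta\}\min\{1,(2-|v_{jk}-t_n|/\epsilon)_+\}.
\]
This gives $\Pp_\pi(|v^*_{jk}-t_n|\le\epsilon,\ w_\epsilon\le\eta)\le\eta+o(1)$. On the other hand, if $|v^*_{jk}-t_n|\le\epsilon$, then $w_\epsilon\le\int_{|u_{jk}|\le3\epsilon}\hat\rho(v^*+u)\,du$. The part of this integral over $|u|>M$ is controlled by i). The part over $|u|\le M$ is $\Op(\epsilon)+o_p(1)$, by \eqref{eq:star}, the product form of $V$, and $\E V_j\le1$. Hence the probability that $|v^*_{jk}-t_n|\le\epsilon$ and $w_\epsilon>\eta$ vanishes as $n\to\infty$ and then $\epsilon\to0$. Since $\eta$ is arbitrary, iii) follows.

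iv) Enclose the indicator of the interval between two Lipschitz functions with values in $[0,1]$ that differ only within distance $\epsilon$ of its endpoints. Apply ii) to both functions and iii) to both endpoints. The coverage probability under $\Pp_\pi$ then tends to $1-\alpha$. The event in question is determined by $Z$ and $U$, so its probability is the same for every $\theta$.
\end{proof}

The efficiency of $\hat Y^\ell$ is now a short consequence of part ii).

\begin{proof}[Proof of Theorem~\ref{thm:eff}]
The estimator $\hat Y^\ell$ is a function of $Z$ and $U$, so its risk is constant. Choose $\pi$ with support in $\Theta$. For any estimator $Y_n$, put $a_n(x,v)=\ell\{R(Y_n,\hat Y(v))\}$. The function $R$ is $1$-Lipschitz in its second argument, and $|\hat Y(v)-\hat Y(v')|\le\sqrt p\,|v-v'|$. Thus Theorem~\ref{thm:post}~ii) applies. With $\alpha_j$ as in Lemma~\ref{lem:coord},
\[
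\min_j|\alpha_j|\,R(Y_n,Z)\le R(Y_n,\hat Y(v^*))\le\max_j|\alpha_j|\,R(Y_n,Z).
\]
Since $\ell$ is bounded, monotone and continuous, $\sup_{r\ge0}|\ell(\alpha r)-\ell(r)|\to0$ as $\alpha\to1$. Therefore
\[
\E_\pi\,\ell\{R(Y_n,Z)\}=\E_\pi\int\ell\{R(Y_n,\hat Y(v))\}\hat\rho(v)\,dv+o(1).
\]
The same identity holds for $\hat Y^\ell$. Standardizing the columns of $Y_n$ does not change $R$, so we may assume that $Y_n\in\mathcal Y$. By the definition of $\hat Y^\ell$, the right side is then at least $r_n+o(1)$. The left side is at most the supremum of the risk over $\Theta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
By Lemma~\ref{lem:basic}~ii), the determinant in $\Lambda$ converges uniformly to the factor given by the last sum in the exponent. By the same lemma, centering is negligible for $k\in\mathcal H$. Thus $\zeta^k$, arranged by decreasing $|z_{ik}|$, converges in law in $\ell^2$ to $\chi_k$.

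Fix $r$, and for $k\in\mathcal H$ let $\mathcal T_k$ be the set of indices of the $r$ largest $|z_{ik}|$. These sets are disjoint with probability tending to one. In the factor of $\Lambda$ that involves $f_j$, replace $\zeta^k$ by its restriction to $\mathcal T_k$ for $k\in\mathcal H\setminus\{j\}$. Also, set the entries of the other $\zeta^k$, $k\ne j$, to zero on these sets. This modification is $\mathcal G_j$-measurable. Its norm tends to zero in probability as first $n$ and then $r$ tend to infinity, because $\max_i|\zeta_{ik}|\to_p0$ for $k\notin\mathcal H$. By \eqref{eq:hell}, the same is true of its effect on the factor in $L^1(\{|u_j|\le M\})$. The same inequality shows that the infinite products in the statement converge in probability in $L^1$.

The modified factor is a finite product over the sets $\mathcal T_k$, multiplied by a likelihood ratio to which Theorem~\ref{thm:lan} applies conditionally. As in the proof of \eqref{eq:oracle}, the latter can be replaced in $L^1$ by
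\[
\exp\sum_{k\notin\mathcal H,\,k\ne j}\Big\{\frac{u_{jk}}{\sigma_k\sqrt n}\sum_i\varphi_j(z_{ij})(z_{ik}-\E z_{ik})-\frac{I_ju_{jk}^2}2\Big\}.
\]
The normalized sums converge to $S$ by the central limit theorem. The extremes of the heavy sources, marked by the other coordinates of the same observations, converge to independent Poisson processes with the marks $\varepsilon_{jkl}$. The convergence is joint, with independent limits, since the Gaussian and Poisson parts of the limit of a row-wise i.i.d.\ array are independent. The finite products are almost surely continuous functions of the limiting points and marks. Letting $r\to\infty$ completes the proof.
\end{proof}

\end{document}
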